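\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Exponential sums over the roots of quartic congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f\in\Z[X]$ be irreducible of degree $4$, with any Galois group. We prove that the Weyl sums of the fractions $r/n$, where $n\le x$ and $f(r)\equiv0\Mod n$, are $O(x^{1-\delta})$ for an absolute constant $\delta>0$. Hooley's theorem of 1964 saves a power of $\log x$. We deduce an upper bound of Brun--Titchmarsh type for the roots modulo primes, and the equidistribution of the roots modulo products of two primes.
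\end{abstract}

\section{Introduction}

Let $f\in\Z[X]$ have degree $d\ge2$, and write $\e(t)=\exp(2i\pi t)$. The distribution modulo~$1$ of the fractions $r/n$ with $f(r)\equiv0\Mod n$ is governed by the sums
\[
S(f,x,h)=\sum_{n\le x}\ \sum_{\substack{r\Mod n\\ f(r)\equiv0\Mod n}}\e\Big(\frac{hr}{n}\Big)\qquad(h\ne0).
\]
For irreducible $f$ the number of terms has order $x$, and Hooley~\cite{H64} established equidistribution by showing that
\[
S(f,x,h)\ll_{f,h}x\,\frac{(\log\log x)^{(d^2+1)/2}}{(\log x)^{(d-\sqrt d)/d!}}.
\]
In degree $2$ one can save a power of $x$~\cite{H63}. Bounds of that strength, with $n$ in an arithmetic progression, lie behind the equidistribution of quadratic roots to prime moduli, due to Duke, Friedlander, and Iwaniec~\cite{DFI} and T\'oth~\cite{To}. Dartyge and Martin~\cite{DM} studied reducible polynomials, for which a main term of size $x$ can appear. Their error terms save a power of $x$ in degree $2$, and a power of $\log x$ for the cubic and quartic polynomials that they treat.

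Can a power of $x$ be saved for irreducible polynomials of higher degree? Kowalski and Soundararajan~\cite{KS} showed that Hooley's theorem is an instance of a general property of the Chinese remainder theorem, so a power saving calls for some further use of the polynomial. Parametrizations of the roots by algebraic integers~\cite{H78,We} lead to incomplete Kloosterman sums that are too short for Weil's bound. Heath-Brown~\cite{HB1} estimated such sums when the denominator factors well, and thus obtained cancellation over a specially constructed set of moduli. This suffices for Chebyshev's problem on the largest prime factor of $f(n)$; see~\cite{DMay,Er} for further polynomials of degree $3$ and $4$, and the recent work of Hu~\cite{Hu} and Lee~\cite{Lee} for all degrees. For the sum over \emph{all} moduli we know of no published power saving beyond degree~$2$. Sawin and Shusterman~\cite[Section~1.1]{SS} mention such a bound as a conceivable consequence of Hooley's conjecture on short Kloosterman sums.

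Our main result settles the question for quartic polynomials.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ such that, for every irreducible $f\in\Z[X]$ of degree $4$,
\[
S(f,x,h)\ll_f x^{1-\delta}\qquad(1\le|h|\le x).
\]
\end{theorem}

This is a special case of the next theorem, whose proof occupies Sections~\ref{planes sec} to~\ref{friable sec}. We include degree $3$, for which the same argument applies and is easier.

\begin{theorem}\label{general}
For every $B\ge1$ there is $\delta>0$ with the following property. Let $f\in\Z[X]$ be irreducible of degree $d\in\{3,4\}$. If $1\le q\le x^\delta$ and $a\in\Z$, and if the integers $h_1,\dots,h_{d-1}$ are not all zero and satisfy $|h_i|\le x^B$, then
\[
\sum_{\substack{n\le x\\ n\equiv a\Mod q}}\ \sum_{\substack{r\Mod n\\ f(r)\equiv0\Mod n}}\e\Big(\frac{h_1r+\dots+h_{d-1}r^{d-1}}{n}\Big)\ll_{f,B}x^{1-\delta}.
\]
\end{theorem}

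\noindent
By the Erd\H os--Tur\'an--Koksma inequality, the discrepancy of the points $(r/n,\dots,r^{d-1}/n)$ in $(\R/\Z)^{d-1}$ is therefore bounded by a negative power of $x$.

A power saving also makes it possible to sieve the moduli. In Section~\ref{primes sec} we prove two consequences, again for irreducible $f$ of degree $3$ or $4$.

\begin{theorem}\label{BT}
There is an absolute constant $\delta>0$ such that, for $x\ge2$ and every interval $I\subset[0,1[$ of length $|I|\ge x^{-\delta}$,
\[
\#\{(p,r)\colon p\le x,\ f(r)\equiv0\Mod p,\ r/p\in I\}\ll_f|I|\,\frac{x}{\log x}.
\]
\end{theorem}

\noindent
In particular, every limiting distribution of the roots to prime moduli has a bounded density.

\begin{theorem}\label{E2}
For each fixed $h\ne0$ and large $x$,
\[
\sum_{\substack{p_1p_2\le x\\ p_1<p_2}}\ \sum_{\substack{r\Mod{p_1p_2}\\ f(r)\equiv0\Mod{p_1p_2}}}\e\Big(\frac{hr}{p_1p_2}\Big)\ll_{f,h}\frac{x\log\log\log x}{\log x}.
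\]
\end{theorem}

\noindent
The number of terms here has order $x\log\log x/\log x$, so the roots are equidistributed modulo products of two primes. We do not obtain equidistribution modulo primes.

We now describe the method. Roots of $f$ correspond to points $\nu$ of a lattice in the field $K=\Q[X]/(f)$. Along a line of this lattice, the summand becomes an additive character of a rational function, to a modulus that is essentially the discriminant of the norm form on the line. For lines parallel to $1$ this is the reciprocity used in~\cite{H78,HB1,DMay,Lee}. When the modulus is friable, Heath-Brown's $q$-analogue of van der Corput's method~\cite{HB1} gives cancellation. The difficulty is that these lines miss most of the lattice. We allow all directions, and prove that the \emph{planes} through the origin with friable discriminant can be weighted so as to cover almost every point evenly, with a power saving in the error (Lemma~\ref{cover}).

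For $d=4$ the planes are the integer points of the Pl\"ucker quadric. We express this quadric through the cubic resolvent of $K$, as is done for index forms in~\cite{GPP}. Factoring the discriminant then turns the quadric into the incidence relation between points and planes in $\Z^3$. One mean square estimate for such incidences (Lemma~\ref{radon}) is thus used twice, in dimensions $3$ and $4$. Its opening step, the recovery of a plane from two of its vectors, comes from Heath-Brown's work on $x^3+2y^3$~\cite{HB2}, which Lachand~\cite{La} applied to friable values of binary cubic forms. For $d\ge5$ we do not know how to produce enough planes with friable discriminant, and the problem remains open.

The letters $p$ and $\ell$ denote primes, and $\bar a$ is an inverse of $a$ modulo the denominator beneath it. Bounds containing $\varepsilon$ hold for every $\varepsilon>0$. The letter $c$ denotes a positive exponent that may change from line to line. It depends at most on $B$ and on exponents occurring in the hypotheses, while implicit constants may also depend on the field and on other data described as fixed. We write $\|g\|$ for the sum of the supremum and the Lipschitz constant of $g$, and $\langle\phi\rangle$ for the mean value of a periodic function $\phi$. An asterisk restricts a sum to fractions in lowest terms.

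\section{Lattice planes}\label{planes sec}

Let $d\in\{3,4\}$, let $N$ be large, and put
\begin{equation}\label{params}
H=N^{1/10},\qquad V=N^2/H,\qquad P=V^{d-1}N^{2-d},\qquad\text{so that}\quad PN^d=V^dH.
\end{equation}
The \emph{content} of a nonzero integer vector is the greatest common divisor of its coordinates, and the vector is \emph{primitive} if its content is $1$. A nonzero decomposable $\omega\in\bigwedge^2\Z^d$ determines the \emph{plane}
\[
\Pi_\omega=\{\nu\in\Z^d\colon\nu\wedge\omega=0\}.
\]
If $\omega$ is primitive, then $\Pi_\omega$ has covolume $|\omega|$ and a reduced basis $\mathbf e_1,\mathbf e_2$ with $\mathbf e_1\wedge\mathbf e_2=\omega$, $|\mathbf e_1|\le|\mathbf e_2|$, and $|\mathbf e_1||\mathbf e_2|\asymp|\omega|$. Let $\Omega$ be the set of primitive decomposable $\omega$ such that
\[
|\omega|\asymp V\qquad\text{and}\qquad|\mathbf e_2|\le V^{1/2}H^{1/200};
\]
here the range $|\omega|\asymp V$ is fixed, and wide enough to contain the supports of the weights used below.

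\begin{lemma}\label{count}
\begin{enumerate}[(i)]
\item There are $O((V/k)^d)$ decomposable $\omega$ of content $k$ with $|\omega|\asymp V$. All but $O(V^dH^{-1/100})$ of the primitive ones belong to $\Omega$.
\item For each such $\omega$, the plane $\Pi_\omega$ contains $O(kH)$ primitive vectors of length $\ll N$.
\item If $\omega\in\Omega$ and $1\le R\le H^{1/4}$, then $\Pi_\omega$ contains $O(H/R)$ nonzero vectors of length $\ll N$ and content at least $R$.
\item If $\nu$ is primitive and $|\nu|\asymp N$, then the solutions $\omega$ of $\nu\wedge\omega=0$ form the lattice $\nu\wedge\Z^d$. It has rank $d-1$ and covolume $|\nu|^{d-2}$, is generated by vectors of length at most $|\nu|$, and contains $O(P)$ vectors of length $\ll V$.
\end{enumerate}
\end{lemma}

\begin{proof}
A reduced basis satisfies $|\mathbf e_1\cdot\mathbf e_2|\le|\mathbf e_1|^2/2$. For planes of covolume $\ll U$ with $|\mathbf e_1|\asymp E$, there are thus $O(E^d)$ choices of $\mathbf e_1$ and $O(E(U/E)^{d-1})$ choices of $\mathbf e_2$, making $O(E^2U^{d-1})$ in all. Summing over dyadic $E\ll U^{1/2}$ with $U=V/k$, or over $E\ll V^{1/2}H^{-1/200}$ with $U=V$, gives (i).

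A lattice of rank $2$ and covolume $U$ has $O(1+N^2/U)$ primitive vectors of length $\ll N$, which gives (ii). For (iii), the lattice $k\Pi_\omega$ has $O(H/k^2+N/(k|\mathbf e_1|))$ nonzero vectors of length $\ll N$, and none unless $k\ll N/|\mathbf e_1|\ll H^{0.505}$. For (iv), complete $\nu$ to a basis of $\Z^d$, and note that $\nu\wedge\Z^d$ is isometric to $|\nu|$ times the projection of $\Z^d$ on $\nu^\perp$.
\end{proof}

Two standard estimates will be used often. The first compares a Riemann sum with an integral. If a lattice $\Lambda$ is generated by vectors of length at most $\rho\ll1$, and $g$ is supported in a fixed ball of the space spanned by $\Lambda$, then for every translate $\Lambda'$ in that space,
\begin{equation}\label{riemann}
\sum_{y\in\Lambda'}g(y)=\frac1{\operatorname{covol}\Lambda}\Big(\int g+O(\rho\|g\|)\Big).
\end{equation}
The second is the large sieve in $\Z^k$~\cite{Hx}. If the points $\vartheta_j\in(\R/\Z)^k$ are at mutual distances $\gg1/U$, then
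\begin{equation}\label{LS}
\sum_j\Big|\sum_{|\nu|\le U}F(\nu)\e(\vartheta_j\cdot\nu)\Big|^2\ll U^k\sum_\nu|F(\nu)|^2,
\end{equation}
and the dual inequality holds with the same constant.

\section{The sum over one plane}\label{one sec}

Let $K$ be a number field of degree $d\in\{3,4\}$, and denote the conjugates of $\nu\in K$ by $\nu_1,\dots,\nu_d$. Fix a nonzero ideal $\fa$ of $\OO_K$. A choice of basis identifies $\fa$ with $\Z^d$ and $K\otimes\R$ with $\R^d$. Fix also a compact set $\mathcal C\subset K\otimes\R$ on which the norm $\Nm$ does not vanish. We define linear forms $\omega_{ij}$ on $\bigwedge^2K$, and a discriminant, by
\[
(\nu\wedge\eta)_{ij}=\nu_i\eta_j-\nu_j\eta_i,\qquad\Delta(\omega)=\prod_{i<j}\omega_{ij}^2.
\]
For $\omega\in\bigwedge^2\fa$ we have $\Delta(\omega)\in\Z$. We call $\omega$ \emph{friable} if $\Delta(\omega)$ is nonzero and has no prime factor exceeding
\[
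Y=N^{1/100}.
\]

An ideal $\fn$ of norm $n$ is \emph{cyclic} if $\OO_K/\fn\cong\Z/n\Z$. Let $M$ be a positive multiple of $\Nm\fa\cdot\operatorname{disc}K$, and let
\[
\lambda\in M^{-1}\OO_K,\qquad\lambda\notin\Q.
\]
Let $\chi\colon\Z\to\C$ be any function of period $M$, bounded by $1$ and supported on the integers coprime to $M$. For cyclic $\fn$ with $(n,M)=1$, write $\lambda_\fn$ for the image of $\lambda$ in $\Z/n\Z$ and put
\[
\Psi(\fn)=\chi(n)\,\e(\lambda_\fn/n).
\]
For all other ideals put $\Psi(\fn)=0$. For $\nu\in\fa$ we abbreviate $\Psi(\nu\fa^{-1})$ to $\Psi(\nu)$; this function is supported on primitive vectors.

\begin{lemma}\label{plane}
Suppose that $M\le Y$ and $|\lambda_i|\le N^B$ for all $i$. If $\omega\in\Omega$ is friable and $g$ is supported in $\mathcal C$, then
\[
\sum_{\nu\in\Pi_\omega}\Psi(\nu)g(\nu/N)\ll\|g\|HN^{-c}.
\]
\end{lemma}

The proof takes up the rest of this section. By a partition of unity we may assume that $\mathcal C$ is a ball, so that the norm has constant sign on it. We write $\Delta=\Delta(\omega)$ and $L=H^{1/2}$; thus $Y=L^{1/5}$.

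\subsection{First step: covering the plane by lines}

Take coordinates on $\Pi_\omega$ with respect to a reduced basis. The $O(L^2)$ points in our sum have coordinates $\ll L^{1.01}$. Let $\mathcal E$ be the set of primitive $\eta\in\Pi_\omega$ with both coordinates in $]L^{0.05},2L^{0.05}]$, and let $\mathcal P$ be the set of primes in $]L^{1/4},2L^{1/4}]$. Define the integer $D_\eta(\nu)$ by $\eta\wedge\nu=D_\eta(\nu)\omega$, and put
\[
\varpi(\nu)=\frac1{|\mathcal E||\mathcal P|}\sum_{\eta\in\mathcal E}\sum_{\ell\in\mathcal P}\ell\,\one_{\ell\mid D_\eta(\nu)}
=1+\frac1{|\mathcal E||\mathcal P|}\sum_{\eta,\ell}\sum_{j=1}^{\ell-1}\e\Big(\frac{jD_\eta(\nu)}\ell\Big).
\]
Two distinct elements of $\mathcal E$ have nonzero determinant of size $O(L^{0.1})$, so they are not proportional modulo $\ell$. The frequencies on the right are therefore distinct in $(\R/\Z)^2$, and $\gg L^{-1/2}$ apart. The dual of~\eqref{LS} gives
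\[
\sum_{\nu\in\Pi_\omega\cap N\mathcal C}|\varpi(\nu)-1|^2\ll\frac{L^{2.02}L^{1/4}}{|\mathcal E||\mathcal P|}\ll L^{1.92}\log L.
\]
By Cauchy's inequality we may insert the weight $\varpi(\nu)$ at a cost of $O(\|g\|L^{1.97})$.

Fix $\eta$ and $\ell$, and choose $\eta^+\in\Pi_\omega$ with $\eta\wedge\eta^+=\omega$. The points with $\ell\mid D_\eta(\nu)$ lie on the lines
\begin{equation}\label{line}
\nu(T)=T\eta+D\eta^+\quad(T\in\Z),\qquad D=\ell D'.
\end{equation}
Put $U=N/|\eta|$, so that $L^{0.94}\ll U\ll L^{0.95}$. The condition $\nu(T)\in N\mathcal C$ confines $T$ to an interval of length $\ll U$, and forces
\[
|D'|\ll\frac{N|\eta|}{\ell V}=\frac H{\ell U}\ll L^{0.81}.
\]
The line $D=0$ contributes nothing, as its only primitive points are $\pm\eta$. Each pair $(\eta,\ell)$, with its weight $\ell$, thus contributes $O(\|g\|H)$ trivially, and the lines with $\ell\mid D'$ contribute $O(\|g\|H/\ell)$.

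We discard a few more pairs by means of the quantity
\[
C(\eta)=\sum_{i=1}^d\frac{\lambda_i\eta_i^{d-2}}{\prod_{j\ne i}\omega_{ij}}\in\frac1{M\Delta}\Z.
\]
The $\eta_i$ are linear forms in the two coordinates of $\eta$, pairwise non-proportional because $\Delta\ne0$. Hence any $d-1$ of their $(d-2)$th powers are linearly independent. The sum vanishes identically when every $\lambda_i$ is replaced by $1$, as one sees from the leading coefficient in the interpolation formula~\eqref{lagrange} below. We may therefore replace $\lambda_i$ by $\lambda_i-\lambda_1$, and since $\lambda\notin\Q$ it follows that $C$ is a nonzero binary form. So $C(\eta)=0$ for at most $d-2$ elements of $\mathcal E$. For each other $\eta$, the nonzero integer $M\Delta C(\eta)\Nm\eta$ is $N^{O(1)}$ and has $O(1)$ prime factors in $\mathcal P$.

After partial summation, it remains to prove that
\begin{equation}\label{goal}
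\sum_{T\in I}\Psi(\nu(T))\ll UN^{-c}\qquad\text{when}\quad\ell\nmid D'\cdot M\Delta C(\eta)\cdot\Nm\eta,
\end{equation}
for every interval $I$ on which $\nu(T)\in N\mathcal C$.

\subsection{The summand on a line}

For $T\in I$, the ideal $\fn=\nu(T)\fa^{-1}$ has norm $n(T)=\pm\Nm\nu(T)/\Nm\fa$, a polynomial in $\Z[T]$. From $\eta_i\nu_j(T)-\eta_j\nu_i(T)=D\omega_{ij}$ we see that
\begin{equation}\label{lagrange}
s(T)=\sum_{i=1}^d\lambda_i\prod_{j\ne i}\frac{\eta_i\nu_j(T)}{D\omega_{ij}}
=\sum_{i=1}^d\lambda_i\prod_{j\ne i}\Big(1+\frac{\eta_j\nu_i(T)}{D\omega_{ij}}\Big)
\end{equation}
is the polynomial of degree less than $d$ that takes the value $\lambda_i$ at the zero of $\nu_i(T)$. Put
\[
m=\ell^{d-1}m',\qquad m'=M|\Delta||D'|^{d-1};
\]
then $\ell\nmid m'$, since $\ell>Y$. The coefficients of $ms(T)$ are rational and are algebraic integers, so $ms\in\Z[T]$. Using the second expression in~\eqref{lagrange} for one value of $i$ and the first for the others, we find
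\begin{equation}\label{divide}
m(\lambda-s(T))=\nu(T)\,\Xi(T)\qquad\text{with}\quad\Xi\in\OO_K[T].
\end{equation}
The same construction applies to any element of $\OO_K$ in place of $\lambda$. It shows that $m\OO_K\subset\Z+\fn$, so that $\OO_K/\fn$ is cyclic at all primes not dividing $m$.

Let $p\mid m$. We call $T$ \emph{admissible at $p$} if either $p\nmid n(T)$, or else $p\nmid M$ and exactly one prime ideal $\mathfrak p$ above $p$ divides $\fn$, and $\mathfrak p$ has degree one. This property, and $\mathfrak p$ itself, depend only on $T$ modulo $p$. If $(n(T),M)=1$, then $\fn$ is cyclic exactly when $T$ is admissible at every $p\mid m$. In that case~\eqref{divide} gives $m\lambda_\fn\equiv ms(T)\Mod{n(T)}$, whence
\begin{equation}\label{recip}
\frac{\lambda_\fn}{n(T)}\equiv\frac{s(T)}{n(T)}+\sum_{p\mid m}u_p(T)\Mod1,
\end{equation}
where $u_p(T)$ lies in the $p$-primary part $\Q_p/\Z_p$ of $\Q/\Z$.

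We compute $u_p$ on an admissible class modulo $p$. If $p\nmid n(T)$, then $u_p=-s/n$. If $p\mid n(T)$, let $\iota\colon K\to\Q_p$ be the completion at $\mathfrak p$, and put $\nu^*(T)=\Nm\nu(T)/\nu(T)\in\OO_K[T]$. Then $\iota\nu^*(T)$ is a unit, and
\[
u_p(T)=\frac{\iota\lambda-s(T)}{n(T)}=\pm\frac{\Nm\fa\cdot\iota\Xi(T)}{m\,\iota\nu^*(T)}.
\]
We take these formulas as the definition of $u_p$ on the admissible classes, and set $u_p=0$ on the others. On every class modulo $p$ we then have
\begin{equation}\label{shape}
u_p(T)=\frac{A_1(T)}{mA_2(T)},\qquad A_1,A_2\in\Z_p[T],\quad A_2(T)\in\Z_p^\times.
\end{equation}

At $p=\ell$ we need more. Since $\nu(T)\equiv T\eta\Mod\ell$, we have
\[
ms(T)\equiv\pm M\Delta C(\eta)\Nm\eta\cdot T^{d-1},\qquad\Nm\fa\cdot n(T)\equiv\pm\Nm\eta\cdot T^d\Mod\ell.
\]
Under the hypothesis in~\eqref{goal}, it follows that for $\ell\nmid T$,
\begin{equation}\label{ell}
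u_\ell(T)=\ell^{1-d}\mathcal R(T),\qquad\mathcal R=-\frac{ms}{m'n}\equiv\frac\gamma T\Mod\ell,\qquad\gamma\not\equiv0\Mod\ell.
\end{equation}

\subsection{Differencing}

Write $\partial_ku(T)=u(T+k)-u(T)$. We use the $q$-analogue of van der Corput's method in the following form.

\begin{lemma}\label{vdC}
Let $I$ be an interval of length $\ll U$, let $u\colon I\cap\Z\to\R/\Z$, and let $R,k_1,\dots,k_J$ be positive integers with $k_iR\le U$. Suppose that $\chi_i$ has period $k_i$ and $|\chi_i|\le1$. Then
\[
\Big|\frac1U\sum_{T\in I}\e(u(T))\prod_{i=1}^J\chi_i(T)\Big|^{2^J}\ll_J\frac1R+\max_{1\le t_i\le R}\Big|\frac1U\sum_{T\in I'}\e\big(\partial_{k_1t_1}\cdots\partial_{k_Jt_J}u(T)\big)\Big|,
\]
where $I'=I\cap(I-\sum k_it_i)$.
\end{lemma}

\begin{proof}
Let $F$ be the summand without the factor $\chi_1$, extended by zero outside $I$. The sum equals $R^{-1}\sum_T\chi_1(T)\sum_{t\le R}F(T+k_1t)$. By Cauchy's inequality its square is
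\[
\ll U^2/R+U\max_{1\le t\le R}\Big|\sum_TF(T+k_1t)\overline{F(T)}\Big|.
\]
The differenced factors $\chi_i(T+k_1t)\overline{\chi_i(T)}$ keep their periods, so we may iterate.
\end{proof}

Since $\Delta$ is $Y$-friable and $N^{O(1)}$, we can write $m'=k_1\cdots k_J$ with $J\ll1$ and all $k_i\ll L^{0.81}$, taking $M$ as one of the factors. By adjoining factors equal to $1$, we make $J$ large in terms of $B$. We apply Lemma~\ref{vdC} with $R=\lfloor L^{0.1}\rfloor$, with these $J$ periods, and with $d-2$ further periods equal to $\ell$. The periodic factors absorb $\chi(n(T))$ and all the conditions of admissibility, and $u$ is the right-hand side of~\eqref{recip}. We examine the effect of the differences on its three parts.

The function $s/n$ is a linear combination of the $1/\nu_i(T)$ with coefficients $N^{O(B)}$, and $|\nu_i(T)|\gg N$ on $I$. Its $j$th derivative is thus $\ll_jN^{O(B)}U^{-j}$. Every shift is $\ll L^{0.91}\ll UL^{-0.03}$, so the iterated difference of $s/n$ is $O(1/N)$ when $J$ is large enough.

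Let $p\mid m'$. A difference $\partial_k$ with $p\mid k$ preserves the classes modulo $p$, and turns a function of the shape~\eqref{shape} into $k$ times another such function. The product of the $k_i$ divisible by $p$ has the same $p$-adic valuation as $m$. Hence the iterated difference of $u_p$ vanishes.

Finally, by~\eqref{ell} and Taylor's formula, the $d-2$ shifts $\ell t$ turn $u_\ell$ into $\ell^{-1}\big(\prod t\big)\mathcal R^{(d-2)}(T)$ for $\ell\nmid T$. Modulo $1$ this is $\gamma'\bar T^{d-1}/\ell$ with $\ell\nmid\gamma'$. The other $J$ shifts are nonzero modulo $\ell$. A nonempty proper subset of $\F_\ell$ is not invariant under a nonzero translation, so each of these differences leaves at least one pole. Outside $O(1)$ classes modulo $\ell$, the final phase is therefore $\mathcal R_1(T)/\ell+O(1/N)$, where $\mathcal R_1\in\F_\ell(T)$ is nonconstant and of bounded degree.

By Weil's bound, in the form~\cite[equation~(3.5.2)]{De}, the sum of $\e(\mathcal R_1(T)/\ell)$ over a complete period is $O(\ell^{1/2})$. The sum over $I'$ is thus $\ll U\ell^{-1/2}+\ell\ll UL^{-1/8}$. This proves~\eqref{goal}, and with it Lemma~\ref{plane}.

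\section{The power saving (Theorems~\ref{main} and~\ref{general})}\label{main sec}

The next lemma says that the planes treated in Lemma~\ref{plane} are enough to recover the sum of an arbitrary bounded function.

\begin{lemma}\label{cover}
There are a fixed function $\Theta$, smooth and positive near $\mathcal C$, and weights $W^*(\omega)\ll N^\varepsilon$, supported on friable $\omega\in\Omega$, such that
\[
\sum_\omega W^*(\omega)\sum_{\nu\in\Pi_\omega}F(\nu)=P\Big(\sum_\nu F(\nu)\Theta(\nu/N)+O(N^{d-c})\Big)
\]
for every function $F\ll1$ supported on the primitive vectors of $N\mathcal C$.
\end{lemma}

We postpone its proof to Sections~\ref{flat sec} and~\ref{friable sec}, and first derive the main estimate in the language of ideals.

\begin{lemma}\label{ideals}
There are $\delta_0=\delta_0(B)\in{}]0,1/2[$ and $M_0=M_0(K)$ such that, if $M_0\mid M$, $M\le x^{\delta_0}$, and $|\lambda_i|\le x^B$ for all $i$, then
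\[
\sum_{\Nm\fn\le x}\Psi(\fn)\ll x^{1-\delta_0}.
\]
\end{lemma}

\begin{proof}
Choose an ideal $\fa$ in each ideal class, and let $M_0$ be divisible by all the numbers $\Nm\fa\cdot\operatorname{disc}K$. It suffices to treat the $\fn$ in the class of $\fa^{-1}$ with $N^d/2<\Nm\fn\le N^d$, where $x^{1/2}\le N^d\le x$. They are the ideals $\nu\fa^{-1}$ with $\nu\in\fa\cap N\mathcal D$. Here $\mathcal D$ is a fixed bounded part of a fundamental domain for the units; its boundary is Lipschitz parametrizable, and the norm is bounded away from zero on it~\cite[Chapter~VI]{Lang}. Let $\mathcal C$ be a small compact neighbourhood of the closure of $\mathcal D$. At a cost of $O(N^{d-c_1})$, we replace $\one_{\mathcal D}$ by a function $0\le g\le1$ supported in $\mathcal C$ with $\|g\|\ll N^{c_1}$.

Apply Lemma~\ref{cover} to $F(\nu)=\Psi(\nu)(g/\Theta)(\nu/N)$, and Lemma~\ref{plane}, with $8B$ in place of $B$, to each of the $O(V^d)$ planes. Since $V^dH=PN^d$, we obtain
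\[
\sum_\nu\Psi(\nu)g(\nu/N)\ll N^{d-c+c_1+\varepsilon},
\]
with $c$ independent of $c_1$. We take $c_1=c/2$.
\end{proof}

We can now prove Theorem~\ref{general}. Let $\theta$ be a root of $f$ and $K=\Q(\theta)$. Enlarge $M_0$ so that $M_0\theta^i\in\OO_K$ for $i<d$ and $\OO_K[1/M_0]=\Z[1/M_0][X]/(f)$. For $(n,M_0)=1$, the map $\fn\mapsto\theta_\fn$ is then a bijection from the cyclic ideals of norm $n$ to the roots of $f$ modulo $n$. Let $\varrho(n)$ be the number of these roots, for any $n$. It is multiplicative and bounded on prime powers~\cite[Theorem~54]{Na}, so $\varrho(n)\ll n^\varepsilon$.

Put $h(X)=\sum h_iX^i$ and suppose that $q\le x^{\delta_0/3}$, where $\delta_0=\delta_0(2B)$. Write $n=n_0n_1$, where every prime factor of $n_0$ divides $M_0q$ and $(n_1,M_0q)=1$. There are $O(x^\varepsilon)$ possible $n_0$, and those exceeding $x^{\delta_0/3}$ contribute $O(x^{1-\delta_0/3+\varepsilon})$. Fix a smaller $n_0$ and a root $r_0$ modulo $n_0$. If $r\equiv r_0\Mod{n_0}$ and $r\equiv r_1\Mod{n_1}$, then
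\[
\e\Big(\frac{h(r)}n\Big)=\e\Big(\frac{h(r_0)\bar n_1}{n_0}\Big)\e\Big(\frac{h(r_1)\bar n_0}{n_1}\Big).
\]
The sum over $n_1$ and $r_1$ is covered by Lemma~\ref{ideals} with $M=M_0qn_0$ and $\lambda=h(\theta)/n_0\notin\Q$, the function $\chi$ accounting for the first factor and for the condition $n_0n_1\equiv a\Mod q$. Theorem~\ref{general} follows with $\delta=\delta_0/4$.

\section{Averages over planes}\label{flat sec}

Let $F$ be a function on $\Z^k$ supported on $|\nu|\ll U$, where $U$ lies between two fixed positive powers of $N$, and put $\widehat F(\vartheta)=\sum_\nu F(\nu)\e(\vartheta\cdot\nu)$. We say that $F$ is \emph{flat with mass $\mathcal X$} if $\sum|F|\ll\mathcal XN^\varepsilon$ and, for some fixed exponent $\tau>0$,
\begin{equation}\label{flat}
\widehat F\Big(\frac vq+\frac\zeta U\Big)\ll\mathcal XN^{-\tau}\qquad(v\in\Z^k,\ q\le N^\tau,\ |\zeta|\le N^\tau).
\end{equation}
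A flat function satisfies
\begin{equation}\label{test}
\sum_\nu F(\nu)\phi(\nu)g(\nu/U)\ll\mathcal XN^{-c}
\end{equation}
whenever $\phi\ll1$ has period at most $N^c$ and $\|g\|\le N^c$. To see this, expand $\phi$ in additive characters and approximate $g$ uniformly by a Fej\'er mean on a large cube. It is enough for $g$ to be given on the rescaled support of $F$, since Lipschitz functions extend.

\begin{lemma}\label{radon}
Let $F\ll N^\varepsilon$ be a function on $\Z^d$, supported on $|\nu|\asymp N$ and flat with mass $N^d$. Then
\[
\sum_{\omega\in\Omega}\Big|\sum_{\nu\in\Pi_\omega}F(\nu)\Big|^2\ll V^dH^2N^{-c},
\]
where $c$ depends only on the exponent in~\eqref{flat}.
\end{lemma}

\begin{proof}
Suppose first that $F$ is supported on primitive vectors. In this case we bound the sum over all primitive decomposable $\omega$ with $|\omega|\asymp V$, and we assume only that $V=N^2/H$ with $N^{1/20}\le H\le N^{1/5}$. We may suppose that $\tau\le1/20$; put $R=N^{\tau/50}$.

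Majorize the range of $\omega$ by $w(\omega/V)$, where $w\ge0$ is smooth, even, and supported in an annulus, and expand the square. By Lemma~\ref{count}, the terms with $\nu'=\pm\nu$ contribute $O(V^dHN^\varepsilon)$. Any other pair $\nu,\nu'$ determines $\omega$ up to sign, through $\nu\wedge\nu'=D\omega$ with $1\le D\ll H$. These pairs contribute
\begin{equation}\label{offdiag}
2\sum_{D\ll H}\sum_{j\ge1}\mu(j)\sum_{Dj\mid\nu\wedge\nu'}F(\nu)\overline{F(\nu')}\,w\Big(\frac{\nu\wedge\nu'}{DV}\Big).
\end{equation}
Given $\nu$ and $\nu\wedge\nu'$, there are $O(1)$ choices of $\nu'$. For each $D$, Lemma~\ref{count} therefore shows that there are $O(V^dHk^{1-d})$ pairs for which $(\nu\wedge\nu')/D$ has content $k$. As $d\ge3$, we may restrict~\eqref{offdiag} to $D>H/R$ and $j\le R$, with an error $O(V^dH^2N^\varepsilon/R)$.

For the remaining $D$, the weight is a function of $(\nu/N,\nu'/N)$ whose derivatives of order $i$ are $O(R^i)$. We multiply it by a fixed smooth cutoff and separate the variables by Fourier inversion. The transform is $\ll_i(1+|\zeta|/R)^{-i}(1+|\zeta'|/R)^{-i}$ uniformly in $D$, so frequencies larger than $R^2$ are negligible.

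Put $m=Dj$; each $m$ arises at most $R$ times. For primitive $\nu$ and $\nu'$, the condition $m\mid\nu\wedge\nu'$ means that $\nu'\equiv t\nu\Mod m$ for a unique unit $t$. For each $t$ we apply Cauchy's inequality and Parseval's identity on $(\Z/m\Z)^d$. The restricted sum is then
\[
\ll1+R^{2d+1}\sup_{|\zeta|\le R^2}\ \sum_{H/R<m\ll HR}m^{1-d}\sum_{v\Mod m}\Big|\widehat F\Big(\frac vm+\frac\zeta N\Big)\Big|^2.
\]
On reducing the fractions, this becomes
\[
\ll1+R^{3d+1}H^{2-d}\sup_{|\zeta|\le R^2}\ \sum_{q\ll HR}\frac1q\ \sideset{}{^*}\sum_{v\Mod q}\Big|\widehat F\Big(\frac vq+\frac\zeta N\Big)\Big|^2.
\]
By~\eqref{flat}, the terms with $q\le N^{\tau/3}$ contribute $O(N^{2d-2\tau/3})$ to the last double sum. By~\eqref{LS}, the others contribute $O(N^{2d-\tau/3+\varepsilon})$. Since $N^{2d}H^{2-d}=V^dH^2$ and $R^{3d+1}\le N^{13\tau/50}$, the first case is proved.

In general, we sort the vectors by their content $k$. By Lemma~\ref{count}(iii), those with $k\ge N^{c_1}$ contribute $O(HN^{\varepsilon-c_1})$ to each inner sum. For $k<N^{c_1}$, let $F_k(\nu)=F(k\nu)$ for primitive $\nu$, and $F_k(\nu)=0$ otherwise. If $c_1$ is small, then truncated M\"obius inversion and~\eqref{test} show that $F_k$ is flat with mass $(N/k)^d$, with an exponent independent of $c_1$. We apply the first case to $F_k$, with $N/k$ and $H/k^2$ in place of $N$ and $H$. The total is $\ll V^dH^2(N^{2c_1-c}+N^{\varepsilon-2c_1})$, which suffices for small $c_1$.
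\end{proof}

We also need a dual statement, in which the flat function lives on the planes.

\begin{lemma}\label{dual}
Let $\Phi\ll N^\varepsilon$ be supported on $\Omega$ and flat with mass $V^d$. For every $F\ll1$ supported on primitive vectors with $|\nu|\asymp N$,
\[
\sum_\omega\Phi(\omega)\sum_{\nu\in\Pi_\omega}F(\nu)\ll PN^{d-c}.
\]
\end{lemma}

\begin{proof}
Let $\psi\ge0$ be smooth and supported in an annulus, with $\psi(\nu/N)=1$ on the support of $F$. For primitive $\nu$ put
\[
G(\nu)=P^{-1}\psi(\nu/N)\sum_{\omega\colon\nu\in\Pi_\omega}\Phi(\omega),
\]
and put $G(\nu)=0$ otherwise. By Lemma~\ref{count}(iv) we have $G\ll N^\varepsilon$. We claim that $G$ is flat with mass $N^d$.

Let $\omega\in\Omega$ and $q,|\zeta|\le H^{1/100}$. We detect primitivity by M\"obius inversion, truncate with Lemma~\ref{count}(iii), and apply~\eqref{riemann} to the cosets of $jq\Pi_\omega$. This gives
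\[
\sum_{\substack{\nu\in\Pi_\omega\\ \nu\text{ primitive}}}\psi\Big(\frac\nu N\Big)\e\Big(\frac{v\cdot\nu}q+\frac{\zeta\cdot\nu}N\Big)=H\phi(\omega)g\Big(\frac\omega V\Big)+O(H^{9/10}N^\varepsilon),
\]
where
\[
\phi(\omega)=\sum_{\substack{j\le H^{1/10}\\ jv\cdot\Pi_\omega\subset q\Z}}\frac{\mu(j)}{j^2},\qquad
g\Big(\frac\omega V\Big)=\frac V{|\omega|}\int_{\Pi_\omega\otimes\R}\psi(y)\e(\zeta\cdot y)\,dy.
\]
The image of $\Pi_\omega$ in $(\Z/q\Z)^d$ is defined by $\nu\wedge\omega\equiv0$, so $\phi$ depends only on $\omega$ modulo $q$. Moreover $\|g\|\ll1+|\zeta|$ on the relevant part of the decomposable cone. The claim now follows from~\eqref{test} applied to $\Phi$.

The function $\psi(\nu/N)\overline{G(\nu)}$ is then flat as well. By Cauchy's inequality and Lemma~\ref{radon},
\[
\sum_\nu|G(\nu)|^2=P^{-1}\sum_\omega\Phi(\omega)\sum_{\nu\in\Pi_\omega}\psi(\nu/N)\overline{G(\nu)}\ll P^{-1}V^dHN^{-c}=N^{d-c}.
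\]
The sum in the lemma is $P\sum_\nu F(\nu)G(\nu)$, and one more application of Cauchy's inequality completes the proof.
\end{proof}

\section{Planes with friable discriminant}\label{friable sec}

In this section we prove Lemma~\ref{cover}. Put $\LL=\bigwedge^2\fa$, a lattice of rank $d'=\binom d2$. If $y\in\mathcal C$, none of the forms $\omega_{ij}$ vanishes identically on $y\wedge\R^d$. By compactness we can fix a smooth function $w\ge0$ on $\LL\otimes\R$, with compact support on which $\Delta\ne0$, such that
\[
\Theta_0(y)=|y|^{2-d}\int_{y\wedge\R^d}w>0\qquad(y\in\mathcal C).
\]

\begin{lemma}\label{weight}
There is a function $W$ on $\LL$ with the following properties.
\begin{enumerate}[(i)]
\item The product $w(\omega/V)W(\omega)$ is $O(N^\varepsilon)$, and vanishes unless $\omega$ is friable.
\item The restriction of $w(\omega/V)(W(\omega)-1)$ to decomposable $\omega$ is flat with mass $V^d$.
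\end{enumerate}
\end{lemma}

\subsection{Deduction of Lemma~\ref{cover}}

Put $W^*(\omega)=w(\omega/V)W(\omega)\one_\Omega(\omega)$. The function in Lemma~\ref{weight}(ii) remains flat when restricted to $\Omega$. Indeed, we detect primitivity by M\"obius inversion with divisors up to $N^c$, and Lemma~\ref{count}(i) bounds both the tail and the contribution of the primitive $\omega\notin\Omega$. By Lemma~\ref{dual}, it is therefore enough to prove Lemma~\ref{cover} with $W$ replaced by $1$.

For primitive $\nu\in N\mathcal C$ and $j\le H$, Lemma~\ref{count}(iv) and~\eqref{riemann} give
\[
\sum_{\omega\in j(\nu\wedge\Z^d)}w(\omega/V)=Pj^{1-d}\big(\Theta_0(\nu/N)+O(H^2/N)\big).
\]
We multiply by $\mu(j)F(\nu)$ and sum. By Lemma~\ref{count}(i) and (ii), the pairs $(\nu,\omega)$ in which $\omega$ has content greater than $H$, or is primitive but not in $\Omega$, contribute $O(V^dH^{99/100})$. Lemma~\ref{cover} follows, with $\Theta=\Theta_0\sum_{j\ge1}\mu(j)j^{1-d}$.

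\subsection{Friable multipliers}

The absolute Galois group of $\Q$ permutes the indices $1,\dots,d$. Let $E$ be the algebra of families $(\alpha_{ij})$ of algebraic numbers, indexed by unordered pairs of distinct indices, that satisfy $\sigma(\alpha_{ij})=\alpha_{\sigma(i)\sigma(j)}$ for all $\sigma$. It is a product of number fields, of total degree $d'$. The rule $(\alpha\omega)_{ij}=\alpha_{ij}\omega_{ij}$ makes $\bigwedge^2K$ a free $E$-module of rank one, generated by $\theta\wedge1$ when $K=\Q(\theta)$. We fix an order $\OO=\Z+t\OO_E$, with $t$ sufficiently divisible that $\OO\LL\subset\LL$. For $\alpha\in\OO$ of nonzero norm,
\[
[\LL:\alpha\LL]=|\Nm\alpha|,\qquad\Delta(\alpha\omega)=(\Nm\alpha)^2\Delta(\omega).
\]
We say that an element \emph{has size $U$} if all its components have absolute value $\asymp U$. A principal ideal has $O(1)$ generators of a given size. Hence we have the \emph{divisor bound}: a fixed lattice in $E$ contains $O(N^\varepsilon)$ elements of given size $N^{O(1)}$ and given norm.

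Put $\Gamma=N^{1/2000}$ and $Z=N^{c_0}\le\Gamma$, where $c_0$ is a small absolute constant. For $N^{1/10}\le U\le N^2$, let $\mathcal A(U)$ be the set of $\alpha\in\OO$ of size $U$ such that all prime factors of $\Nm\alpha$ lie in $]Z,Y]$. With suitable constants in the definition of size,
\begin{equation}\label{many}
|\mathcal A(U)|\gg U^{d'}N^{-\varepsilon}.
\end{equation}
To prove this, put $U_0=U^{1/2000}$ and consider the $\pi\in\OO$ with $|\pi_{ij}-U_0|\le U_0/2$ for all $i,j$. Their norms are less than $Y$. The proportion of classes $\pi$ modulo $p$ with $p\mid\Nm\pi$ is at most $\min(d'/p,1-p^{-d'})$, because $\Nm1=1$. By the fundamental lemma of the sieve~\cite[Chapter~6]{IK}, there are $\gg U_0^{d'}(\log N)^{-d'}$ such $\pi$ whose norm has no prime factor up to $Z$. We form all products of $2000$ of them; each product occurs $O(N^\varepsilon)$ times by the divisor bound.

Define
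\[
W_U(\xi)=\frac1{|\mathcal A(U)|}\sum_{\substack{\beta\in\mathcal A(U)\\ \xi\in\beta\LL}}|\Nm\beta|\qquad(\xi\in\LL).
\]
If $\xi$ has size $U\Gamma$, then $W_U(\xi)\ll N^\varepsilon$ by~\eqref{many} and the divisor bound. If moreover $W_U(\xi)\ne0$, then $\xi$ is friable, since $\Delta(\xi/\beta)\ll\Gamma^{12}=o(Y)$. Every $\beta\in\mathcal A(U)$ permutes the classes of $\LL$ modulo any $q\le Z$. Applying~\eqref{riemann} to the cosets of $q\beta\LL$, we find
\begin{equation}\label{WU}
\sum_\xi W_U(\xi)\phi(\xi)g\Big(\frac\xi{U\Gamma}\Big)=(U\Gamma)^{d'}\Big(\langle\phi\rangle\int g+O\Big(\frac{q\|g\|}\Gamma\Big)\Big)
\end{equation}
for every $\phi\ll1$ of period $q\le Z$ and every $g$ supported in a fixed ball.

When $d=3$, every element of $\LL$ is decomposable, and Lemma~\ref{weight} follows with $W=W_{V/\Gamma}$. From now on $d=4$.

\subsection{The cubic resolvent}

The decomposable elements of $\LL=\Z^6$ are the zeros of the Pl\"ucker form, which in suitable integer coordinates is $Q=x_1y_1+x_2y_2+x_3y_3$. Passing from a pair of indices to its complement defines an involution $\alpha\mapsto\alpha'$ of $E$. The fixed algebra $E_0$ has degree $3$; it is the cubic resolvent of $K$. Let $\mathfrak D$ be the determinant of the matrix of conjugates of our basis of $\fa$, and put
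\[
b(\omega)=\mathfrak D^{-1}(\omega_{12}\omega_{34},\ \omega_{13}\omega_{42},\ \omega_{14}\omega_{23}).
\]
A permutation of the indices permutes these three products and multiplies them by its sign, and it multiplies $\mathfrak D$ by its sign too. Thus $b$ is a quadratic map from $\bigwedge^2K$ to $E_0$, and
\[
Q(\omega)=\Tr b(\omega),\qquad b(\alpha\omega)=\alpha\alpha'\,b(\omega).
\]
We identify $\OO\cap E_0=\Z+t\OO_{E_0}$ with $\Z^3$, and use the dual basis on its dual lattice, so that the trace pairing becomes the scalar product. If $t$ is sufficiently divisible, $b(\LL)$ lies in this dual lattice. Hence
\begin{equation}\label{bilinear}
Q(\alpha\xi)=a\cdot b(\xi),\qquad\text{where }a=\alpha\alpha'\in\Z^3\text{ and }b(\xi)\in\Z^3.
\end{equation}
The equation $Q(\alpha\xi)=0$ therefore says that $b(\xi)$ lies in the plane $a^\perp$ of $\Z^3$.

Define $N_1,H_1,V_1$ by
\[
H_1=N_1^{1/10},\qquad V_1=N_1^2/H_1,\qquad V_1N_1=V^2,
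\]
so that $N_1=N^{38/29}$ and $V_1^3H_1=V^4$. Let $\Omega_1\subset\bigwedge^2\Z^3=\Z^3$ be the corresponding set from Section~\ref{planes sec}, and put
\[
\mathcal A=\{\alpha\in\mathcal A(V_1^{1/2})\colon\alpha\alpha'\in\Omega_1\}.
\]
Each $a$ arises from $O(N^\varepsilon)$ elements $\alpha\in\mathcal A(V_1^{1/2})$, and if it is imprimitive then its content exceeds $Z$. By~\eqref{many} and Lemma~\ref{count}(i), we still have $|\mathcal A|\gg V_1^3N^{-\varepsilon}$. With $U=N_1^{1/2}/\Gamma$, we define
\[
W(\omega)=\frac1{|\mathcal A|}\sum_{\substack{\alpha\in\mathcal A,\ \xi\in\LL\\ \alpha\xi=\omega}}|\Nm\alpha|\,W_U(\xi).
\]
Part (i) of Lemma~\ref{weight} follows from the divisor bound and the properties of $W_U$.

For part (ii), put $R=Z^{1/10}$ and let $c_1>0$ be small, with $N^{c_1}\le R$. Let $q_0,|\zeta_0|\le N^{c_1}$ and $\kappa\in q_0^{-1}\Z^6$, and write $g(y)=w(y)\e(\zeta_0\cdot y)$. We must compare
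\[
S_1=\sum_{Q(\omega)=0}\e(\kappa\cdot\omega)g(\omega/V)\qquad\text{and}\qquad S_2=\sum_{Q(\omega)=0}W(\omega)\e(\kappa\cdot\omega)g(\omega/V).
\]
We will show that both equal
\begin{equation}\label{both}
V^4\big(\mathfrak S\mathfrak J+O(N^{-c})\big),\qquad\mathfrak S=\sum_{q\le R}\ \sideset{}{^*}\sum_{j\Mod q}\Big\langle\e\Big(\frac{jQ(\omega)}q+\kappa\cdot\omega\Big)\Big\rangle,
\end{equation}
where $\mathfrak J$ is the density at $0$ of the image of the measure $g(y)\,dy$ under $Q$.

\subsection{The sum $S_1$}

This is the classical circle method; we check the uniformity in $\kappa$ and $\zeta_0$. Let
\[
\Sigma(\vartheta)=\sum_\omega\e(\vartheta Q(\omega)+\kappa\cdot\omega)g(\omega/V).
\]
Restrict $\omega$ to a cube containing the support, and write $w$ as a Fourier integral. The sum then factors into three sums of the form $\sum_{x,y}\e(\vartheta xy+\gamma x+\gamma'y)$. Summing first over $y$ gives, uniformly in the linear terms,
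\[
\Sigma(\vartheta)\ll V^{6+\varepsilon}\Big(\frac1q+\frac1V+\frac q{V^2}\Big)^3\qquad\text{if }|\vartheta-j/q|\le q^{-2},\ (j,q)=1.
\]
For $T\le V$, let $\mathfrak M(T)$ be the set of $\vartheta\in\R/\Z$ with $|q\vartheta-j|\le T/V^2$ for some $q\le T$. It has measure $O(T^2/V^2)$. By Dirichlet's theorem, $\Sigma(\vartheta)\ll V^{6+\varepsilon}T^{-3}$ outside it, and $\mathfrak M(V)=\R/\Z$. Summing dyadically, the integral of $|\Sigma|$ outside $\mathfrak M(R)$ is $O(V^{4+\varepsilon}/R)$.

For $\vartheta=j/q+z/V^2$ with $q,|z|\le R$, equation~\eqref{riemann} gives
\[
\Sigma(\vartheta)=V^6\Big\langle\e\Big(\frac{jQ(\omega)}q+\kappa\cdot\omega\Big)\Big\rangle\int g(y)\e(zQ(y))\,dy+O(R^3V^5).
\]
The mean value is at most $q^{-3}$ in modulus, since $Q$ is unimodular. The integral is $O(|z|^{-3})$, since the Fourier transform of $g$ has bounded $L^1$ norm. Integrating over $z$ and summing over $j/q$ yields~\eqref{both} for $S_1$.

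\subsection{The sum $S_2$}

Let $u=(u_\infty,u_0)$, where $u_\infty\in E\otimes\R$ has size $1$ and $u_0\in\OO/q_0\OO$. For $\mathbf b\in\Z^3$ put
\[
r_u(\mathbf b)=\sum_{b(\xi)=\mathbf b}W_U(\xi)\,\e(\kappa\cdot u_0\xi)\,g(u_\infty\xi/N_1^{1/2}).
\]
By~\eqref{bilinear}, writing $a=\alpha\alpha'$ and $u(\alpha)=(\alpha/V_1^{1/2},\alpha)$, we have
\begin{equation}\label{S2}
S_2=\frac1{|\mathcal A|}\sum_{\alpha\in\mathcal A}|\Nm\alpha|\sum_{\mathbf b\in a^\perp}r_{u(\alpha)}(\mathbf b).
\end{equation}

We approximate $r_u$ by a truncated singular series. The map $b$ is a submersion wherever $\Delta\ne0$. The image of the measure $g(u_\infty y)\,dy$ under $b$ therefore has a density $\sigma_u\ll1$, supported on elements of size $1$. Its Lipschitz constant is $O(N^{c_1})$, both in its argument and in $u_\infty$. Define
\[
G_u\Big(\frac vq\Big)=\Big\langle\e\Big(\frac{v\cdot b(\xi)}q+\kappa\cdot u_0\xi\Big)\Big\rangle,\qquad
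A_q(\mathbf b)=\sideset{}{^*}\sum_{v\Mod q}G_u\Big(\frac vq\Big)\e\Big({-}\frac{v\cdot\mathbf b}q\Big),
\]
and
\[
r_u^\sharp(\mathbf b)=\sigma_u(\mathbf b/N_1)\sum_{q\le R}A_q(\mathbf b).
\]

\begin{lemma}\label{model}
The functions $r_u$ and $r_u^\sharp$ are $O(N^\varepsilon)$, and have Lipschitz constant $O(N^{c_1+\varepsilon})$ in $u_\infty$. Their difference is flat with mass $N_1^3$, uniformly in $u$, $\kappa$, and $\zeta_0$, with an exponent independent of $c_1$.
\end{lemma}

\begin{proof}
For $r_u$ the first two assertions follow from the divisor bound. For $r_u^\sharp$ we need
\begin{equation}\label{Aq}
\sum_{q\le R}|A_q(\mathbf b)|\ll N^\varepsilon\qquad\text{for $\mathbf b$ of size $N_1$}.
\end{equation}
The bilinear form attached to $v\cdot b(\xi)$ is that of $Q$ with one argument multiplied by $v\in E_0$. As $Q$ is unimodular, squaring the Gauss sum gives
\[
|G_u(v/q)|^2\le q^{-6}\#\{\xi\in\LL/q\LL\colon v\xi\in q\LL\}\ll q^{-6}(\Nm\mathfrak d)^2,
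\]
where $\mathfrak d$ is the ideal $(v,q)$ of $\OO_{E_0}$. Each $\mathfrak d\mid q$ arises from $O(q^3/\Nm\mathfrak d)$ classes $v$, so that $A_q(\mathbf b)\ll q^\varepsilon$.

Outside a fixed finite set of primes, $E$ is unramified, our lattices are locally the maximal orders of $E$ and $E_0$ up to isomorphism, and $b$ is a unit times the relative norm. Call $p$ bad if it lies in this set, or divides $q_0$ or the numerator of $\Nm\mathbf b$. Write $q=q_1q_2$, where $q_1$ collects the bad primes. Then $A_q=A_{q_1}A^0_{q_2}$, where $A^0$ is the multiplicative function obtained by taking $\kappa=0$. At a good prime the relative norm is surjective on units, so for $k\ge1$,
\[
\sum_{i=0}^kA^0_{p^i}(\mathbf b)=\frac{\#\{\xi\Mod{p^k}\colon b(\xi)\equiv\mathbf b\}}{p^{3k}}=\frac{|(\OO_E/p^k)^\times|}{p^{3k}|(\OO_{E_0}/p^k)^\times|}.
\]
This is $1+O(1/p)$ and does not depend on $k$. Hence $\sum_{q_2\le R}|A^0_{q_2}|\ll(\log N)^{O(1)}$. There are $O(N^\varepsilon)$ possible $q_1\le R$, and~\eqref{Aq} follows.

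For flatness, let $q,|\zeta|\le R$, with $v/q$ in lowest terms. Since $qq_0\le Z$, equation~\eqref{WU} gives
\[
\widehat{r_u}\Big(\frac vq+\frac\zeta{N_1}\Big)=N_1^3\Big(G_u\Big(\frac vq\Big)\int\sigma_u(y)\e(\zeta\cdot y)\,dy+O(R^3/\Gamma)\Big).
\]
Apply~\eqref{riemann} to each of the $O(R^4)$ fractions occurring in $r_u^\sharp$. Only $v/q$ gives a main term, and we obtain the same formula for $r_u^\sharp$ with error $O(R^7/N_1)$. Both errors are $O(1/R)$.
\end{proof}

We apply Lemma~\ref{radon} in dimension $3$, followed by Cauchy's inequality. For each fixed $u$,
\[
\sum_{a\in\Omega_1}\Big|\sum_{\mathbf b\in a^\perp}(r_u-r_u^\sharp)(\mathbf b)\Big|\ll V_1^3H_1N^{-c_2}=V^4N^{-c_2},
\]
with $c_2$ independent of $c_1$. In~\eqref{S2} the parameter $u$ varies with $\alpha$. We therefore move $u_\infty$ to the nearest point of a grid of mesh $N^{-2c_1}$. This changes the inner sum above by $O(H_1N^{\varepsilon-c_1})$, and leaves $O(N^{18c_1})$ values of $u$. Recall that $|\Nm\alpha|/|\mathcal A|\ll N^\varepsilon$ and that each $a$ comes from $O(N^\varepsilon)$ elements $\alpha$. Replacing $r$ by $r^\sharp$ in~\eqref{S2} thus costs
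\[
\ll V^4N^\varepsilon(N^{18c_1-c_2}+N^{-c_1}),
\]
which is acceptable when $c_1\le c_2/20$.

It remains to sum $r_u^\sharp$ over $a^\perp$, for $u=u(\alpha)$. As $a$ is primitive, a reduced fraction $v/q$ gives the trivial character of $a^\perp$ exactly when $v\equiv ja\Mod q$ with $(j,q)=1$. As $a\in\Omega_1$, the lattice $a^\perp$ is generated by vectors of length at most $N_1H_1^{-1/3}$. By~\eqref{riemann},
\[
\sum_{\mathbf b\in a^\perp}r_u^\sharp(\mathbf b)=\frac{N_1^2}{|a|}\int_{a^\perp\otimes\R}\sigma_u\ \cdot\sum_{q\le R}\ \sideset{}{^*}\sum_{j\Mod q}G_u\Big(\frac{ja}q\Big)+O(R^6H_1^{2/3}).
\]
By~\eqref{bilinear}, $G_u(ja/q)$ is the mean value of $\e(jQ(\alpha\xi)/q+\kappa\cdot\alpha\xi)$. Since $\alpha$ is invertible modulo $qq_0$, the double sum is $\mathfrak S$. The quantity $|a|^{-1}\int\sigma_u$ is the density at $0$ of the image of $g(u_\infty y)\,dy$ under the map
\[
y\mapsto a\cdot b(y)=V_1Q(u_\infty y).
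\]
It therefore equals $\mathfrak J/(V_1|\Nm u_\infty|)=V_1^2\mathfrak J/|\Nm\alpha|$. Substituting in~\eqref{S2}, and using $N_1^2V_1^2=V^4$, we obtain~\eqref{both} for $S_2$. This proves Lemma~\ref{weight}, and completes the proof of Theorems~\ref{main} and~\ref{general}.

\section{Primes and products of two primes (Theorems~\ref{BT} and~\ref{E2})}\label{primes sec}

\subsection{Proof of Theorem~\ref{BT}}

Let $a_n$ be the number of roots $r$ modulo $n$ with $r/n\in I$. For squarefree $q\le x^c$, Theorem~\ref{general} and the Erd\H os--Tur\'an inequality give
\[
\sum_{\substack{n\le x\\ q\mid n}}a_n=|I|\sum_{\substack{n\le x\\ q\mid n}}\varrho(n)+O(x^{1-c}).
\]
The series $\sum_{q\mid n}\varrho(n)n^{-s}$ is the product of $\zeta_K(s)$ and a series whose terms, at $s=3/4$, have absolute sum $O(q^\varepsilon)$. The number of ideals of norm at most $y$ is a constant times $y$ plus $O(y^{3/4})$. The last sum is therefore $C_f\gamma(q)x+O(x^{3/4}q^\varepsilon)$, where $\gamma$ is multiplicative and
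\[
1-\gamma(p)=\Big(\sum_{k\ge0}\frac{\varrho(p^k)}{p^k}\Big)^{-1}.
\]
By the prime ideal theorem, $\prod_{p\le z}(1-\gamma(p))\asymp1/\log z$. An upper bound sieve~\cite[Chapter~6]{IK}, with level and sifting limit equal to small powers of $x$, now gives
\[
\sum_{p\le x}a_p\ll|I|\frac x{\log x}+x^{1-c},
\]
which proves the theorem.

\subsection{Proof of Theorem~\ref{E2}}

Let $\delta_0=\delta_0(1)$ be as in Lemma~\ref{ideals}. Since $\varrho(p)\ll1$, the terms with $p_1\le(\log x)^4$ or $p_1>x^{\delta_0/10}$ contribute $O(x\log\log\log x/\log x)$. In the remaining terms we replace the condition $p_2>p_1$ by $p_2\nmid M_0p_1$, with a negligible error. Let $\Sigma_y$ be the contribution of $y<p_1\le2y$.

We apply Cauchy's inequality to the sum over $p_2$ and its root, and extend that sum to all cyclic ideals $\fn$ of norm $n\le x/y$ coprime to $M_0$:
\[
|\Sigma_y|^2\ll\frac xy\sum_\fn\Big|\sum_{\substack{p_1\le x/n\\ p_1\nmid n}}\ \sum_{f(r_1)\equiv0\Mod{p_1}}\e\Big(\frac{hr_1\bar n}{p_1}\Big)\e\Big(\frac{h\theta_\fn\bar p_1}n\Big)\Big|^2.
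\]
On expanding the square, the terms with $p_1=p_1'$ contribute $O(x)$ to the sum. When $p_1\ne p_1'$, the sum over $\fn$ is $O((x/y)^{1-\delta_0})$ by Lemma~\ref{ideals}, applied with
\[
M=M_0p_1p_1',\qquad\lambda=h\theta\Big(\frac1{p_1}-\frac1{p_1'}\Big),\qquad\chi(n)=\e\Big(\frac{hr_1\bar n}{p_1}-\frac{hr_1'\bar n}{p_1'}\Big).
\]
Hence $\Sigma_y\ll xy^{-1/2}+x^{1-\delta_0/4}$. The sum over dyadic $y\ge(\log x)^4$ is $O(x/(\log x)^2)$, and the theorem follows.

\end{document}
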